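\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\gam}{\gamma}
\newcommand{\Gam}{\Gamma}
\newcommand{\bGam}{\overline{\Gamma}}
\newcommand{\Lam}{\Lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\GL}{\mathrm{GL}_2}
\newcommand{\dv}{\mathsf{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
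\numberwithin{equation}{section}

\title{Correlations of multiplicities in short intervals\\
for all finite index subgroups of the modular group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hashimoto (2012), building on Bogomolny--Leyvraz--Schmit (1996) and Peter (2002), determined the correlations of every order of the multiplicities in the length spectrum of a congruence subgroup of the modular group. We remove the congruence hypothesis. We also obtain an error term and uniformity in the shifts, and we shorten the average from all traces up to $x$ to any interval of length $\exp((\log x)^{1/2+\ve})$. The main step is to show that a subgroup of finite index and its congruence closure have nearly the same multiplicity at every trace up to $x$, with $x^{o(1)}$ exceptions.
\end{abstract}

\section{Introduction}

The Selberg trace formula links the lengths of the closed geodesics on a hyperbolic surface to the eigenvalues of its Laplacian. On an arithmetic surface the lengths occur with exponentially large multiplicities, and the fluctuations of these multiplicities are visible in the statistics of the eigenvalues \cite{BLS,Ru}. For the modular surface, their pair correlation was computed by Bogomolny--Leyvraz--Schmit \cite{BLS} and established rigorously by Peter \cite{Pe}. Lukianov \cite{Lu} obtained the mean square for $\Gam_0(n)$ with $n$ squarefree and for quaternion groups. Hashimoto \cite{Ha} found the correlations of every order for congruence subgroups of the modular group.

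These proofs write the multiplicity as a sum of class numbers, and no such expression is known for a noncongruence subgroup. The closest result that we know for these groups is due to Kontorovich--Zhang \cite{KZ}. They show that, in a Zariski dense subgroup containing a parabolic element, all but $O(x^{1-\delta})$ of the locally admissible integers up to $x$ are traces. They do not determine the multiplicities.

Averages over short intervals have been studied for the first moment. For the modular group, Bykovskii \cite{By} treated intervals of traces of length $x^{\ve}$, and remarked that his method reaches length $\exp(c\sqrt{\log x\log\log x})$. Soundararajan--Young \cite{SY} reached $(\log x)^{2+\ve}$ under the generalized Riemann hypothesis. For general congruence subgroups, intervals of length $x^{1/3+\ve}$ are covered by Acosta Reche \cite{Ac}.

Our aim is to obtain the correlations of every order for every subgroup of finite index, in essentially the range indicated by Bykovskii.

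\medskip
\noindent{\bf Notations and the main results.}
Let $\Lam:=\SL(\bZ)$, and let $\Gam\subset\Lam$ be any subgroup of finite index containing $-I$. Its \emph{congruence closure} $\bGam:=\bigcap_N\Gam\,\Gam(N)$ is the smallest congruence subgroup containing it. For $t\ge3$, let $m_\Gam(t)$ be the number of primitive conjugacy classes of $\Gam$ with trace $t$. Let $F_\Gam(m;N)$ be the proportion of elements of trace $m$ in the image of $\Gam$ in $\SL(\bZ/N\bZ)$. For ${\bf r}\in\bZ^k$, put
\begin{align}\label{const}
c_\Gam^{(k)}({\bf r}):=\lim_{N=n!,\ n\to\infty}N^{k-1}\sum_{m\bmod N}F_\Gam(m+r_1;N)\cdots F_\Gam(m+r_k;N).
\end{align}
This limit exists and is an Euler product (Proposition \ref{local}).

\begin{thm}\label{main}
Let $k\ge1$ and $0<\ve<1/2$. For $\exp((\log x)^{1/2+\ve})\le h\le x$ and all integers $r_1,\dots,r_k$ with $|r_i|\le x/2$, we have, as $x\to\infty$,
\begin{align*}
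\sum_{x<t\le x+h}\prod_{i=1}^k m_\Gam(t+r_i)
=\Big(c_\Gam^{(k)}({\bf r})+O\big(e^{-(\log x)^{\ve/5}}\big)\Big)
\int_x^{x+h}\prod_{i=1}^k\frac{u+r_i}{\log(u+r_i)}\,du .
\end{align*}
The implied constant depends only on $\Gam$, $k$ and $\ve$.
\end{thm}

For fixed ${\bf r}$, summation over dyadic intervals shows that the sum over all $t<x$ is
\[
\big((k+1)^{k-1}c_\Gam^{(k)}({\bf r})+o(1)\big)\,\mathrm{li}_k(x^{k+1}),\qquad \mathrm{li}_k(x):=\int_2^x(\log u)^{-k}du .
\]
For congruence subgroups this is the main theorem of \cite{Ha}; the factor $(k+1)^{k-1}$, which comes from the change of variable, is omitted there. The case $k=1$ of Theorem \ref{main} is the prime geodesic theorem for norms in $(X,X+Y]$, where $X^{1/2}\exp((\log X)^{1/2+\ve})\le Y\le X$, on every finite cover of the modular surface.

Most of the paper is devoted to comparing $\Gam$ with $\bGam$ trace by trace.

\begin{thm}\label{comp}
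Let $0<b<1$ and $\ve>0$. Then
\[
|m_\Gam(t)-m_{\bGam}(t)|\le t\,e^{-(\log t)^b}
\]
for all but $O\big(\exp((\log x)^{(5+b)/6+\ve})\big)$ integers $3\le t\le x$. If all quadratic Dirichlet $L$-functions are zero-free in a fixed half-plane $\mathrm{Re}\,s>1-\theta$ with $\theta>0$, then $(5+b)/6$ can be replaced by $(1+b)/2$.
\end{thm}

Such a half-plane has been announced in \cite{OAI}; nothing else in this paper depends on it. We expect that $m_\Gam(t)-m_{\bGam}(t)=o(t/\log t)$ with no exceptions, but we do not prove this.

The proof goes as follows. The difference of the multiplicities is essentially the sum of the character of a representation $\rho$ of $\Lam$ over the classes of trace $t$. An ideal class group permutes these classes. So if the sum is large for many $t$, the same is true for a very large number of tensor products of $\GL^+(\bQ)$-conjugates of $\rho$. In Section 3 we develop the spectral gaps which separate these tensor products from each other. In Section 4 we show that only $x^{O(1)}$ separated representations can correlate with a set of traces, unless that set is very small.

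Several ingredients come from earlier work. Producing many noncongruence objects from one by conjugation is a step in the work of Calegari--Dimitrov--Tang \cite{CDT}, and we use their form of Ihara's lemma. Lemma \ref{pairs} is a version of Linnik's basic lemma (see \cite{ELMV}). Proposition \ref{sieve} was suggested by the collapse of random groups above density $1/2$ \cite{Gr}. Lemma \ref{descent} is close in spirit to an argument of Ab\'ert--Elek \cite{AE}. Section 5 combines the approaches of \cite{Pe,Ha} and \cite{By} with local densities of the kind computed in \cite{Ge}.

Throughout, $\|\gam\|$ is the Euclidean norm of $\gam\in\Lam$, $\dv(n)$ and $\omega(n)$ count the divisors and the prime factors of $n$, $\bZ_p$ is the ring of $p$-adic integers, and $\bE$ denotes an average. The parameters $x,X,W,P$ are sufficiently large. Constants may depend on $\Gam$ and on the fixed parameters $k,s,A,b,\alpha,\ve$.

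\section{Length spectra for subgroups of finite index}

In this section we express the multiplicities as character sums and prove two counting lemmas.

\subsection{Ideal classes and the modular group}

For $t\ge3$, let $\epsilon_t:=(t+\sqrt{t^2-4})/2$ and let $\cC_t$ be the set of conjugacy classes of $\Lam$ with trace $t$. If $\gam\in\cC_t$ is the $j$-th power of a primitive class, give it the weight
\[
w(\gam):=\frac{\log\epsilon_t}{j\sqrt{t^2-4}} .
\]
Let $u_\gam$ be the largest integer modulo which $\gam$ is scalar. The classes with $u_\gam=u$ correspond to the classes of primitive binary quadratic forms of discriminant $D=(t^2-4)/u^2$, and their total weight is $u^{-1}L(1,(\frac{D}{\cdot}))$ by the class number formula \cite{Sa}. In particular,
\begin{align}\label{trivial}
\frac1t\ll w(\gam)\ll\frac{\log t}{t},\qquad \sum_{\gam\in\cC_t}w(\gam)\ll(\log t)^2,\qquad \#\cC_t\ll t(\log t)^2 .
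\end{align}
By reduction theory, each class contains a matrix with $\|\gam\|\le2t$.

Let $\chi_\Gam$ be the character of $\Ind_\Gam^\Lam1$ and put
\[
I_\Gam(t):=\sum_{\gam\in\cC_t}w(\gam)\chi_\Gam(\gam).
\]
By the induction formula (\cite{VZ}, see also \cite[\S2.3]{Ha}), $I_\Gam(t)\sqrt{t^2-4}/\log\epsilon_t$ counts the classes of trace $t$ in $\Gam$, with weight $1/j$ on $j$-th powers of primitive classes. The proper powers contribute $O(t^{1/2}(\log t)^3)$, and so
\begin{align}\label{mI}
m_\Gam(t)=\frac{t}{\log t}\big(I_\Gam(t)+O(t^{-1/3})\big).
\end{align}

The set $\cC_t$ can be identified with the set of lattices $\mathfrak L\subset\bQ(\epsilon_t)$ stable under $\epsilon_t$, up to factors of positive norm. The class of $\mathfrak L$ is that of the matrix of $\epsilon_t$ in a positively oriented basis. Hence the narrow class group $G_t$ of $\bZ[\epsilon_t]$ acts on $\cC_t$, and we write the action as $\gam\mapsto\fa\gam$. It preserves the multiplier ring of $\mathfrak L$, and therefore $w$. If $\fa$ is an integral ideal of norm prime to $t^2-4$, then $\fa\gam$ is the class of $g^{-1}\gam g$ for an integral matrix $g$ of determinant $N\fa$.

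Let $\psi_t$ be the primitive quadratic character attached to $\bQ(\epsilon_t)$. We call a prime $p$ \emph{split for $t$} if $p\nmid t^2-4$ and $\psi_t(p)=1$.

\subsection{Conjugates of a representation}

A \emph{congruence group} is a subgroup of $\SL(\bQ)$ containing some $\pm\Gam(N)$ with finite index. Representations of these groups are always finite dimensional and unitary, have finite image, and are trivial on $-I$. The character of $\pi$ is $\chi_\pi$. A representation is \emph{purely noncongruence} if no nonzero vector is fixed by a congruence group.

Let $\rho$ be the orthogonal complement of $\Ind_{\bGam}^\Lam1$ in $\Ind_\Gam^\Lam1$. Put $R:=\dim\rho$ and $\vp:=\chi_\rho$, so that
\begin{align}\label{diff}
I_\Gam(t)-I_{\bGam}(t)=\sum_{\gam\in\cC_t}w(\gam)\vp(\gam).
\end{align}
The representation $\rho$ is real. It is purely noncongruence, because a $\Gam(N)$-invariant function on $\Gam\backslash\Lam$ factors through $\bGam\backslash\Lam$. In estimating \eqref{diff} we may assume $R\ge1$.

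A homothety class of lattices in $\bQ^2$ is a collection of vertices, one in the Bruhat--Tits tree of each prime $p$, almost all standard. We call these vertices its \emph{$p$-coordinates}. For $g\in\GL^+(\bQ)$ write $\sigma^g(\gam):=\sigma(g^{-1}\gam g)$. Up to equivalence, $\rho^g$ depends only on the class $v$ of $g\bZ^2$, and we denote it by $\rho_v$. For a finite family $\cV$ of classes, $\rho_\cV:=\bigotimes_{v\in\cV}\rho_v$ is a real representation of their common stabilizer.

We identify an integer $d\ge1$ with the class of $\bZ\oplus d\bZ$, so that $\rho_d$ is a representation of $\Gam_0(d)$. Let $d_1,\dots,d_j$ divide $M$ and let $\pi=\Ind_{\Gam_0(M)}^\Lam(\rho_{d_1}\otimes\dots\otimes\rho_{d_j})$. If $\gam\in\cC_t$ and $(M,t^2-4)=1$, then
\begin{align}\label{char}
\chi_\pi(\gam)=\sum_{\fm}\prod_{i=1}^j\vp(\fm_{d_i}\gam),
\end{align}
where $\fm$ runs over the ideals of $\bZ[\epsilon_t]$ with cyclic quotient of order $M$, and $\fm_d$ is the divisor of $\fm$ of norm $d$. Indeed, the fixed points of $\gam$ on $\Lam/\Gam_0(M)$ are the stable sublattices of $\mathfrak L$ with cyclic quotient of order $M$, and these are the lattices $\fm\mathfrak L$.

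\subsection{Counting conjugacy classes}

A monic quadratic polynomial with a root modulo $p^a$ factors modulo $p^a$. Hence its roots modulo $c$ lie in at most $2^{\omega(c)}$ classes modulo $c^\flat:=\prod_{p^a\|c}p^{\lceil a/2\rceil}$.

\begin{lem}\label{factor}
Let $X\le t\le2X$, $K\ge2$ and $1\le H\le X$. All but $O(X(\log X)^4/K)$ classes in $\cC_t$ contain a product $vgv'$ with $v,g,v'\in\Lam$ and
\[
\|v\|,\|v'\|\ll K(X/H)^{1/2},\qquad \|g\|\ll KH .
\]
\end{lem}

\begin{proof}
If the closed geodesic rises above height $K$ in the cusp, the class contains a matrix with first column $(a,c)$ and $0<|c|<X/K$. The class is determined by $c$ and $a\bmod c$, and $c\mid a^2-ta+1$. So the number of such classes is at most
\[
2\sum_{c\le X/K}2^{\omega(c)}c/c^\flat\ll \frac XK\prod_{p\le X}\Big(1+\frac4p+O(p^{-2})\Big)\ll\frac{X(\log X)^4}K .
\]
For the other classes, the axis stays within distance $\log K+O(1)$ of the orbit $\Lam i$. Choose a representative $\gam$ and a point $z$ on its axis within this distance of $i$. Cut the segment from $z$ to $\gam z$ into pieces of lengths $\log(X/H)$, $2\log H$ and $\log(X/H)$, up to $O(1)$. Let $vi$ and $vgi$ be orbit points nearest to the two cuts, and put $v':=(vg)^{-1}\gam$. The bounds follow from $\|g\|^2=2\cosh\mathrm{dist}(i,gi)$.
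\end{proof}

\begin{lem}\label{pairs}
Let $t_1,t_2\in[X,2X]$ and $X^{9/10}\le Y\le X$. Up to simultaneous conjugation in $\Lam$, there are at most $Y(\log X)^{O(1)}$ noncommuting pairs $\gam_1,\gam_2\in\Lam$ with $\tr\gam_i=t_i$ and $|\tr(\gam_1^{-1}\gam_2)|\le Y$.
\end{lem}

\begin{proof}
Fix $\tau=\tr(\gam_1^{-1}\gam_2)$ and put
\[
\kappa:=\tau^2-t_1t_2\tau+t_1^2+t_2^2-4=-\det(\gam_1\gam_2-\gam_2\gam_1)\ll X^3 .
\]
If $\kappa=0$, the matrices would share an eigenvector, hence also its Galois conjugate, and would commute. So $\kappa\ne0$, and $1,\gam_1,\gam_2,\gam_1\gam_2$ is a basis of $M_2(\bQ)$ whose multiplication table is determined by $t_1,t_2,\tau$. By the Skolem--Noether theorem, the number of classes of pairs with these traces is at most $2\prod_p\#\mathcal F_p$, where $\mathcal F_p$ is the subtree fixed by one such pair in the tree of $p$.

If $\mathcal F_p$ contains a path of length $l$, both matrices are upper triangular modulo $p^l$ in some basis, and so $p^l\mid\kappa$. Let $e=e_p$ be maximal such that $\gam_i=a_i+p^eM_i$, with $a_i\in\bZ_p$ and with $M_1,M_2$ preserving a lattice $v_0$. The vertices preserved by $M_1$ and $M_2$ form a subtree. At a vertex of degree at least three both $M_i$ would be scalar modulo $p$, contrary to the choice of $e$. So this subtree is a path. A vertex of $\mathcal F_p$ at distance $l>e$ from $v_0$ is a $\gam_1,\gam_2$-stable line modulo $p^l$, and it reduces to an $M_1,M_2$-stable line modulo $p^{l-e}$. There are therefore at most $2p^e$ such vertices, and the same bound is trivial for $1\le l\le e$. Hence $\#\mathcal F_p\le p^e(1+\mathrm{ord}_p\kappa)^2$.

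Thus $\tau$ contributes at most $2f\dv(|\kappa|)^2$ classes, where $f:=\prod_pp^{e_p}$. Substituting $\gam_i=a_i+p^eM_i$ gives
\[
f^4\mid\kappa,\qquad f^2\mid t_1^2-4,\qquad f^2\mid2\tau-t_1t_2 .
\]
So $f\ll X^{3/4}$, and $f$ takes $X^{o(1)}$ values. Each $f>X^{1/4}$ contributes at most $X^{o(1)}(Y/f+f)$, and these values contribute $O(Y)$ in all.

For $f\le X^{1/4}$ we use that each $n$ has a divisor $c\le n^{1/10}$ with $\dv(n)\ll\dv(c)^{O(1)}$ \cite[Lemma 2.2]{FI}. The conditions $f^2\mid2\tau-t_1t_2$ and $c\mid\kappa$ confine $\tau$ to $O(2^{\omega(c)})$ classes modulo $\mathrm{lcm}(f^2,c^\flat)\ll X^{4/5}$. The total is therefore
\[
\ll Y\sum_{f,c\le X}\frac{f\,\dv(c)^{O(1)}}{\mathrm{lcm}(f^2,c^\flat)}
\le Y\prod_{p\le X}\ \sum_{e,a\ge0}\frac{(a+1)^{O(1)}p^{e}}{p^{\max(2e,\lceil a/2\rceil)}} .
\]
Each factor is $1+O(1/p)$, which proves the lemma.
\end{proof}

\section{Spectral gaps for tensor products}

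\subsection{Twisted Laplacians}

For a representation $\sigma$ of a congruence group $\Delta$, let $\lambda(\sigma;\Delta)$ be the bottom of the spectrum of the Laplacian on functions on the upper half plane $\bH$ with $f(\gam z)=\sigma(\gam)f(z)$ for $\gam\in\Delta$. It is the infimum of $\int|\nabla f|^2/\int|f|^2$, with integrals over $\Delta\backslash\bH$. It is an eigenvalue if it is less than $1/4$, it is unchanged by induction, and it does not increase under restriction. Put
\[
\eta(\sigma):=\min\Big\{\frac18,\ \inf_{\Delta'}\lambda(\sigma;\Delta')\Big\},
\]
where $\Delta'$ runs over the congruence groups in $\Delta$. The value of $\eta$ is unchanged by restriction and induction between congruence groups, by conjugation in $\GL^+(\bQ)$, and by tensoring with a representation that is trivial on a congruence group. Its value on a direct sum is the minimum of its values on the summands.

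We use Selberg's bound $\lambda_1\ge3/16$ \cite{Sel} in the form
\begin{align}\label{selberg}
\int_{\Delta\backslash\bH}|a-\bar a|^2\le6\int_{\Delta\backslash\bH}|\nabla a|^2 ,
\end{align}
for a scalar function $a$ with mean $\bar a$ and any congruence group $\Delta$. We also use the Poincar\'e inequality on the standard fundamental domain $\mathcal D$ of $\Lam$, and on the union of two adjacent copies of $\mathcal D$. Chaining the latter along paths of copies shows that every subgroup of index $n$ in $\Lam$ has $\lambda_1\gg n^{-2}$.

\begin{lem}\label{ball}
There is an even probability measure $\mu_W$ on $\Lam$, supported on $\|\gam\|\ll W$, with $\mu_W(\gam)\ll W^{-2}$ everywhere and $\mu_W(\gam)\gg W^{-2}$ for $\|\gam\|\le2W$, such that the following hold for every representation $\pi$ of $\Lam$. Here $\pi(\mu_W):=\sum_\gam\mu_W(\gam)\pi(\gam)$, and all constants are absolute.

\noindent{\rm(i)} The operator norm of $\pi(\mu_W)$ is $O(W^{-\min\{\lambda(\pi;\Lam),1/8\}})$.

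\noindent{\rm(ii)} If $\lambda(\pi;\Lam)\le1/\log W$ and $\dim\pi\le W^{1/4}$, then $\tr\pi(\mu_W)\gg1$.
\end{lem}

\begin{proof}
Let $B$ be the average over hyperbolic discs of radius $2\log W+C_0$, with $C_0$ a large constant. It is a function $b(\lambda)$ of the Laplacian. The standard estimates for spherical functions (see \cite{Iw}) give
\[
W^{-3\lambda}\ll b(\lambda)\ll W^{-2\lambda}\quad(0\le\lambda\le3/16),\qquad |b(\lambda)|\ll W^{-1/2}\quad(\lambda\ge3/16).
\]
Fix a bump function $\phi\ge0$ supported inside $\mathcal D$. Let $\mu_W(\gam)$ be proportional to $\int_\bH\phi\cdot B(\phi\circ\gam^{-1})$. This has the stated size and support. For a vector $\xi$ put $f_\xi(z):=\frac12\sum_\gam\phi(\gam^{-1}z)\pi(\gam)\xi$. Then $\|f_\xi\|_2=\|\phi\|_2|\xi|$, and unfolding gives
\[
\langle Bf_\xi,f_{\xi'}\rangle=c_W\langle\pi(\mu_W)\xi,\xi'\rangle,\qquad c_W\asymp1 .
\]
This proves (i). It also shows that $\pi(\mu_W)$ is Hermitian, with all eigenvalues at least $-O(W^{-1/2})$.

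In case (ii), let $f$ be a normalized eigenfunction for $\lambda(\pi;\Lam)$, and let $\xi$ be its mean on $\mathcal D$. Then $\int_{\mathcal D}|f-\xi|^2\ll1/\log W$, so $|\xi|\asymp1$ and $|\langle f,f_\xi\rangle|\gg1$. Hence $\langle Bf_\xi,f_\xi\rangle\gg1$, and $\pi(\mu_W)$ has an eigenvalue $\gg1$. The other eigenvalues sum to at least $-O(W^{-1/4})$.
\end{proof}

We record two more properties of $\mu_W$:
\begin{align}\label{mass}
\mu_W(\{|\tr\gam|\le2\})\ll W^{-1/2},\qquad \mu_W([\gam])\ll\frac{\log W}{Wt}\quad([\gam]\in\cC_t).
\end{align}
The first follows from the divisor bound. For the second, $\|g^{-1}\gam g\|\ll W$ forces the distance $\delta$ from $gi$ to the axis of $\gam$ to satisfy $\cosh\delta\ll W/t$. Modulo $\gam$, this confines $gi$ to a region whose unit neighbourhood has area $O((W/t)\log W)$.

\begin{lem}\label{descent}
For every $n$ there are an integer $Q\ge5$ and $c>0$ with the following property. If $(M,Q)=1$ and $\sigma$ is a representation of $\Gam_0(M)$ of dimension $n$, then
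\[
\eta(\sigma)\ge\min\{c,\lambda(\sigma;\Delta_M)\},\qquad \Delta_M:=\pm(\Gam_1(M)\cap\Gam(Q)).
\]
If moreover $\sigma$ is purely noncongruence, then $\eta(\sigma)\gg M^{-4}$, with a constant depending only on $n$ and the order of the image of $\sigma$.
\end{lem}

\begin{proof}
Let $N$ be a multiple of $MQ$, where $Q$ is specified below, and suppose that $\lambda:=\lambda(\sigma;\pm\Gam(N))<c$. We claim that the eigenspace $\mathcal E$ of $\lambda$ has dimension at most $n$. Normalize the area to be $1$. For a unit vector $f\in\mathcal E$, \eqref{selberg} applied to $|f|$ gives $\int\big||f|^2-1\big|\ll\lambda^{1/2}$. If $f_0,\dots,f_n\in\mathcal E$ were orthonormal, then by polarization the Gram matrix of $f_0(z),\dots,f_n(z)$ would be within $O_n(\lambda^{1/2})$ of the identity on average. But it is singular for every $z$. This proves the claim when $c$ is small.

The group $\Gam_0(M)$ acts on $\mathcal E$ by $f\mapsto\sigma(\gam)f\circ\gam^{-1}$, through its image modulo $N$. In this image, each of
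$u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $u'=\left(\begin{smallmatrix}1&0\\M&1\end{smallmatrix}\right)$
is conjugate to its $a^2$-th power for every $a$ prime to $N$. If one of them has an eigenvalue of order $m$ on $\mathcal E$, then $(\bZ/m\bZ)^\times$ contains at most $n$ squares, so $m$ is bounded. Hence $u^{Q_0}$ and $u'^{Q_0}$ act trivially, for some $Q_0=Q_0(n)\ge3$. Put $Q:=Q_0^2$.

Modulo $N$, these two elements generate a group containing the image of $\Gam_1(M)\cap\Gam(Q)$. This can be checked one prime at a time. It is clear for $p\nmid MQ$. For $p\mid MQ$, it follows from the Gauss decomposition and the identity
\[
\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}1&0\\y&1\end{pmatrix}
=\begin{pmatrix}1&0\\y/a&1\end{pmatrix}\begin{pmatrix}a&0\\0&1/a\end{pmatrix}\begin{pmatrix}1&x/a\\0&1\end{pmatrix},\qquad a=1+xy .
\]
So the functions in $\mathcal E$ are $\Delta_M$-equivariant, and $\lambda\ge\lambda(\sigma;\Delta_M)$.

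If $\sigma$ is purely noncongruence, a $\Delta_M$-equivariant function has mean zero on the quotient of $\bH$ by $\Delta_M\cap\ker\sigma$. This group has index $O(M^2)$ in $\Lam$, and the last assertion follows.
\end{proof}

\subsection{Reduction to boxes}

The next lemma removes some factors from a tensor product, at the cost of doubling the others. Its constant does not depend on the number of factors.

\begin{lem}\label{deriv}
Let $\cV_0,\cV_1$ be finite families of lattice classes, and let $n\ge4\dim\rho_{\cV_0}$ be squarefree. Suppose that, for each $p\mid n$, the members of $\cV_1$ have a common $p$-coordinate $y_p$, and the members of $\cV_0$ have a common $p$-coordinate $x_p\ne y_p$. Then, with an absolute constant,
\[
\eta(\rho_{\cV_0}\otimes\rho_{\cV_1})\gg\min_{\cV_1'}\eta(\rho_{\cV_1}\otimes\rho_{\cV_1'}).
\]
Here $\cV_1'$ is obtained from $\cV_1$ by replacing $(y_p)_{p\mid n}$ with a different tuple $(y'_p)_{p\mid n}$, where each $y_p'$ is at distance $0$ or $2$ from $y_p$.
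\end{lem}

\begin{proof}
Call the minimum $\eta_1$; we may assume it is positive. Let $\Delta\subset\SL(\bQ)$ be the group which fixes the $p$-coordinates of all members of both families for $p\nmid n$, and fixes all vertices but the last on the path from $x_p$ to $y_p$ for $p\mid n$. Let $\Delta_1\subset\Delta$ be the stabilizer of $(y_p)_{p\mid n}$. By strong approximation $[\Delta:\Delta_1]\ge n$. For $\delta\in\Delta\setminus\Delta_1$, the family $\delta\cV_1$ is one of the $\cV_1'$.

Let $\Delta'\subset\Delta_1$ be a congruence group. Put $\sigma:=\rho_{\cV_0}$ and
\[
E:=\Ind_{\Delta'}^\Delta\rho_{\cV_1}=\bigoplus_{y\in\Delta/\Delta_1}E_y .
\]
On a small congruence group, $E_y$ is a multiple of $\rho_{y\cV_1}$. Since $\lambda(\sigma\otimes\rho_{\cV_1};\Delta')=\lambda(\sigma\otimes E;\Delta)$, it suffices to bound the latter from below.

Give $\Delta\backslash\bH$ area $1$, and write $|\cdot|$ for the Hilbert--Schmidt norm. View an equivariant function for $\sigma\otimes E$ as a field of linear maps $S(z)$ from the dual of $\sigma$ to $E$. Suppose that $\int|S|^2=1$ and $\int|\nabla S|^2=\lambda$. Then $A:=(SS^*)^{1/2}$ is equivariant for $\mathrm{End}\,E$, has rank at most $\dim\sigma$, and satisfies $|A|=|S|$. By the Araki--Yamagami inequality \cite{AY}, the map $S\mapsto(SS^*)^{1/2}$ is $\sqrt2$-Lipschitz for $|\cdot|$. So $\int|\nabla A|^2\le2\lambda$.

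Let $A'$ be the off-diagonal part of $A$ with respect to the blocks $E_y$. By the definition of $\eta_1$,
\[
\int|A'|^2\le2\lambda/\eta_1 .
\]
The norms $a_y(z):=|A_{yy}(z)|$ of the diagonal blocks define a function on $\Delta\backslash(\bH\times\Delta/\Delta_1)=\Delta_1\backslash\bH$. Its mean satisfies $\bar a^2\le1/n$, and \eqref{selberg} gives $\int\sum_y|a_y-\bar a|^2\le12\lambda$.

Let $q_y(z)$ be the operator norm of the orthogonal projection from $E_y$ to the range of $A(z)$. Then $q_y\le1$ and $\sum_yq_y^2\le\dim\sigma$. Composing $A$ with the projection onto its range, we obtain
\[
|A|\le|A'|+\Big(\sum_yq_y^2a_y^2\Big)^{1/2}\le|A'|+\bar a(\dim\sigma)^{1/2}+\Big(\sum_y|a_y-\bar a|^2\Big)^{1/2}.
\]
Taking $L^2$-norms gives $1\le(2\lambda/\eta_1)^{1/2}+\frac12+(12\lambda)^{1/2}$. Hence $\lambda\gg\eta_1$.
\end{proof}

We need two results on the congruence subgroup problem.

\smallskip
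\noindent(a) Every subgroup of finite index in $\SL(\bZ[1/p])$ contains a principal congruence subgroup \cite{Me,Ser}.

\smallskip
\noindent(b) Let $p,q$ be primes, let $N\ge3$ be prime to $p$, and put $g_p:=\diag(1,p)$. If two homomorphisms $\alpha,\beta:\Gam(N)\to\bF_q$ satisfy $\alpha=\beta^{g_p}$ on $\Gam(N)\cap\Gam_1(p)$, then both vanish on a congruence subgroup \cite[Lemma 4.6.3]{CDT}.

\begin{lem}\label{ihara}
Let $\sigma$ be a purely noncongruence representation of $\Gam_0(M)$. Let $p>\dim\sigma$ be a prime dividing neither $6M$ nor the order of the image of $\sigma$, and put $g:=\diag(p^{-1},p)$. Then $\bar\sigma\otimes\sigma^g$ is purely noncongruence.
\end{lem}

\begin{proof}
The completion of $\SL(\bQ)$ with respect to the finite index subgroups of $\Lam$ is an extension of $\SL(\mathbb A_f)$ by the congruence kernel $C$. The group $C$ is the intersection of the closures of the groups $\Gam(N)$. So a representation is purely noncongruence exactly when $C$ fixes no nonzero vector. The group $\SL(\mathbb A_f)$ acts on the classes of irreducible representations of $C$.

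Let $\Sigma$ be the set of constituents of $\sigma|_C$. It is permuted by $K_p:=\SL(\bZ_p)$. Since $K_p$ is generated by pro-$p$ subgroups and $\#\Sigma<p$, this action is trivial. If the lemma fails, there is $\tau\in\Sigma\cap g\Sigma$. Its stabilizer is open and contains $K_p$ and $gK_pg^{-1}$. It therefore contains $\SL(\bQ_p)$, and also a subgroup of finite index in $\SL(\bZ[1/p])$.

The latter subgroup acts by conjugation on the finite group $C/\ker\tau$. By (a), some $\Gam(N)$ acts trivially, and by continuity so does $C$. Hence $\tau$ is a nontrivial character, of order prime to $p$. A power of $\tau$ gives a nonzero $\SL(\bQ_p)$-invariant homomorphism $\alpha_0:C\to\bF_q$, with $q\ne p$ prime. Write $\alpha_0=\beta_0^{g_p}$. Then $\beta_0$ is also $\SL(\bQ_p)$-invariant.

Since $p\ge5$, the group $\SL(\bF_p)$ is perfect with trivial Schur multiplier, and so $H^2(K_p,\bF_q)=0$. By inflation and restriction, $\alpha_0$ and $\beta_0$ extend to the inverse image of $K_p$. This inverse image is the intersection of the closures of the $\Gam(N)$ with $p\nmid N$. So they come from homomorphisms $\alpha,\beta:\Gam(N)\to\bF_q$ for one such $N\ge3$.

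The difference $\alpha-\beta^{g_p}$ vanishes on $C$. After enlarging $N$, it vanishes on some $\Gam(Np^e)$. Its restriction to $\Gam(N)\cap\Gam_1(p)$ then factors through a $p$-group, and is zero. Now (b) gives $\alpha_0=0$, a contradiction.
\end{proof}

For pairwise coprime integers $m_1,\dots,m_s>1$, put
\[
\rho[m_1,\dots,m_s]:=\bigotimes_{S\subset\{1,\dots,s\}}\rho_{m_S},\qquad m_S:=\prod_{i\in S}m_i .
\]
A \emph{box} is a family $\{y_1,y_1'\}\times\dots\times\{y_s,y_s'\}\times\{z\}$ of $2^s$ lattice classes. Here $y_i\ne y_i'$ are tuples of coordinates on the $i$-th of $s$ disjoint finite sets of primes, and $z$ gives the remaining coordinates. Apply the elementary divisor theorem to two opposite corners. It shows that the representation attached to the box is conjugate to $\rho[m_1,\dots,m_s]$, where $\mathrm{ord}_p\,m_i$ is the distance between the $p$-coordinates of $y_i$ and $y_i'$.

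\begin{prop}\label{box}
For each $s$ there is $P_0=P_0(\Gam,s)$ such that, for any primes $p_i\mid m_i$ with $p_i>P_0$,
\[
\eta(\rho[m_1,\dots,m_s])\gg\eta(\rho[p_1^2,\dots,p_s^2])\gg(p_1\cdots p_s)^{-8}.
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{deriv} with $n=p_1$ to the faces $\cV_0=\{m_S:1\notin S\}$ and $\cV_1=\{m_S:1\in S\}$. Each $\cV_1\cup\cV_1'$ is a box whose representation is conjugate to $\rho[p_1^2,m_2,\dots,m_s]$. Repeating this for $p_2,\dots,p_s$ gives the first inequality. By Lemma \ref{ihara} and induction on $s$, the real representation $\rho[p_1^2,\dots,p_s^2]$ is purely noncongruence. Its dimension and the order of its image are bounded. So Lemma \ref{descent} gives the second inequality.
\end{proof}

\subsection{Boxes at large primes}

The last bound is too weak for the primes that we shall use. In this subsection we improve it for most primes, by passing through the class groups.

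For a function $f$ on a finite abelian group, written multiplicatively, put $\partial_hf(x):=f(hx)\overline{f(x)}$. The Gowers norms are defined by $\|f\|_{U^1}:=|\bE f|$ and $\|f\|_{U^{s+1}}^{2^{s+1}}:=\bE_h\|\partial_hf\|_{U^s}^{2^s}$. With $a_S:=\prod_{i\in S}a_i$, they satisfy \cite[\S11.1]{TV}
\begin{align}\label{gcs}
\Big|\bE_{x,a_1,\dots,a_s}\prod_{S\subset\{1,\dots,s\}}f_S(a_Sx)\Big|\le\prod_S\|f_S\|_{U^s}.
\end{align}
For $\gam\in\cC_t$, let $\vp_\gam$ be the function $x\mapsto\vp(x\gam)$ on $G_t$.

\begin{lem}\label{gowers}
For every $s\ge1$ and $A>0$,
\[
\sum_{3\le t\le W}\frac1t\sum_{\gam\in\cC_t}\|\vp_\gam\|_{U^s}\ll W(\log W)^{-A}.
\]
\end{lem}

\begin{proof}
By \eqref{trivial}, H\"older's inequality and dyadic decomposition, it suffices to show for every $A$ that
\begin{align}\label{gow}
W^{-2}\sum_{3\le t\le W}\sum_{\gam\in\cC_t}\|\vp_\gam\|_{U^s}^{2^s}\ll(\log W)^{-A}.
\end{align}
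Put $l:=\lceil(\log\log W)^2\rceil$. Choose $s$ disjoint sets, each of $l$ primes between $\max(P_0,10)$ and $l^2$, and let $n\le l^{2sl}$ be the product of all these primes. For $t$ uniform modulo $n$ they split independently, each with probability $(p-3)/2p\ge1/3$. So, apart from a proportion $O(e^{-cl})$ of the residue classes, each set contains at least $l/4$ split primes. The excluded classes contribute acceptably to \eqref{gow}.

Fix one of the other classes $t_0\bmod n$. Let $n_i$ be the product of the split primes in the $i$-th set, and put $M:=n_1\cdots n_s$. Let $d_i^0,d_i^1$ be independent uniform divisors of $n_i$. For $\gam\in\cC_t$ with $t\equiv\pm t_0\bmod n$, put
\[
\Phi(\pm\gam):=\bE_{N\fm=M}\,\bE_{\bf d}\prod_{e\in\{0,1\}^s}\vp\big(\fm_{d_1^{e_1}\cdots d_s^{e_s}}\gam\big).
\]
The average over any one pair $d_i^0,d_i^1$ is a square, so $\Phi\ge0$. After summation over $\gam\in\cC_t$, it is the squared $L^2$-norm of a convolution with a probability measure on $G_t$. This norm does not increase when that measure is replaced by the uniform one. Making the replacement for each $i$ gives
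\[
\sum_{\gam\in\cC_t}\|\vp_\gam\|_{U^s}^{2^s}\le\sum_{\gam\in\cC_t}\Phi(\gam).
\]
Hence $t_0$ contributes $O(\sum\mu_W(\gam)\Phi(\gam))$ to \eqref{gow}, the sum being over hyperbolic $\gam\in\Lam$ with $\tr\gam\equiv\pm t_0\bmod n$.

The terms with $d_i^0=d_i^1$ for some $i$ contribute $O(2^{-l/4})$ after summation over $t_0$. By \eqref{char}, each other ${\bf d}$ gives the term $2^{-\omega(M)}\chi_\pi(\gam)$, where $\pi$ is induced from the representation of a box. Proposition \ref{box} gives $\eta(\pi)\gg l^{-16s}$. By \eqref{mass}, we may include the nonhyperbolic $\gam$ in the sum of $\chi_\pi$, at a cost $n^{O(1)}W^{-1/2}$. The condition $\tr\gam\equiv\pm t_0$ is detected by at most $n^3$ matrix entries of the regular representation of $\Lam/\pm\Gam(n)$. Apply Lemma \ref{ball}(i) to the tensor product of this representation with $\pi$. The total contribution is at most $n^{O(1)}W^{-cl^{-16s}}$, and \eqref{gow} follows.
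\end{proof}

\begin{prop}\label{large}
Let $s\ge2$ and $A>0$. For all but a proportion $O((\log P)^{-A})$ of the $s$-tuples of distinct primes in $(P,2P]$, we have
\[
\eta(\rho[p_1^2,\dots,p_s^2])\ge\frac1{100s\log P}.
\]
\end{prop}

\begin{proof}
Put $W:=P^{100s}$ and $L:=\log W$. Call a tuple \emph{bad} if the inequality fails.

\smallskip
\noindent{\bf (i) A bad tuple gives a large character sum.}
Put $M:=(p_1\cdots p_s)^2$ and $\sigma:=\rho[p_1^2,\dots,p_s^2]$. Lemma \ref{descent} gives $\lambda(\sigma;\Delta_M)<1/L$. The group $\Delta_M$ is normal in $\Delta:=\pm(\Gam_0(M)\cap\Gam(Q))$, with quotient $(\bZ/M\bZ)^\times$. So there is a character $\psi$ of this quotient such that $\pi:=\Ind_\Delta^\Lam(\psi\otimes\sigma)$ has $\lambda(\pi;\Lam)<1/L$. As $\dim\pi\ll M\ll W^{1/50}$, Lemma \ref{ball}(ii) gives
\begin{align}\label{big}
\sum_\gam\mu_W(\gam)\chi_\pi(\gam)\gg1 .
\end{align}

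The nonhyperbolic $\gam$ contribute $o(1)$, by \eqref{mass}. So do the $\gam$ with $(M,(\tr\gam)^2-4)>1$. Indeed, $|\chi_\pi(\gam)|$ is at most a constant times the number of fixed points of $\gam$ on $\Lam/\Gam_0(M)$. By Lemma \ref{ball}(i) and \eqref{selberg}, the reduction of $\mu_W$ modulo $M$ is at most a constant times the uniform measure. The contribution is therefore bounded by a constant times the proportion of upper triangular matrices in $\SL(\bZ/M\bZ)$ whose diagonal entries are $\pm1$ modulo some $p_i$. This is $O(1/P)$.

Let $\gam\in\cC_t$ with $(M,t^2-4)=1$. Then $\chi_\pi(\gam)=0$ unless $\gam\in\pm\Gam(Q)$. In that case the sign is determined by $t\bmod Q$, and as in \eqref{char},
\[
\chi_\pi(\gam)=[\Lam:\pm\Gam(Q)]\sum_{N\fp_i=p_i}\psi\big(\pm\epsilon_t\bmod\fp_1^2\cdots\fp_s^2\big)\prod_{S}\vp(\fp_S^2\gam).
\]
The factor $\psi(\cdots)$ has modulus $1$ and does not depend on $\gam\in\cC_t$.

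Let $P_*$ be the number of primes in $(P,2P]$. For $a\in G_t$, let $2P_*\nu(a)$ be the number of prime ideals $\fp$ above split primes in $(P,2P]$ with $\fp^2\in a$. Then $\nu$ has mass at most $1$. By \eqref{mass}, the function
\[
f(\gam):=WtL^{-1}\mu_W([\gam])\,1_{\pm\Gam(Q)}(\gam)\,\vp(\gam)
\]
on $\cC_t$ is bounded, and it does not depend on the primes. Sum \eqref{big} over the bad tuples and average over the action of $G_t$. We find that their proportion is
\begin{align}\label{prop}
\ll\frac LW\sum_{3\le t\ll W}\frac1t\sum_{\gam\in\cC_t}\Theta(\gam),
\end{align}
where
\[
\Theta(\gam):=\sum_{a_1,\dots,a_s\in G_t}\nu(a_1)\cdots\nu(a_s)\Big|\bE_{x\in G_t}f(x\gam)\prod_{S\ne\emptyset}\vp_\gam(a_Sx)\Big| .
\]

\smallskip
\noindent{\bf (ii) The measure $\nu$ has few large Fourier coefficients.}
Put $B:=A+6$. Since $\sum_{3\le t\ll W}\dv(t^2-4)\ll WL^3$, the $t$ with $\dv(t^2-4)>L^B$ contribute $O(L^{-A})$ to \eqref{prop}. For the other $t$, genus theory gives $\#G_t[2]\le2^{\omega(t^2-4)}\le L^B$.

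Count lattice points in a sector for a reduced form, as in the proof of the class number formula. This shows that each class of $G_t$ contains $O(Y(\log t)/t+t^{O(1)}Y^{1/2})$ integral ideals of norm at most $Y$. Take $Y=(2P)^m$, with $m=m(s)$ so large that the first term dominates. By unique factorization of ideals prime to $t^2-4$, the $m$-fold convolution of $\nu$ is $O(L^{B+m+1}/t)$ everywhere. Since $\#G_t\ll tL^2$, Parseval's identity gives
\[
\sum_{\xi\in\widehat{G_t}}|\hat\nu(\xi)|^{2m}\ll L^{B+m+3},\qquad\hat\nu(\xi):=\sum_a\nu(a)\bar\xi(a).
\]
So for $0<\theta\le1$ there are at most $K(\theta):=\theta^{-2m}L^{B+m+4}$ characters with $|\hat\nu(\xi)|>\theta$.

\smallskip
\noindent{\bf (iii) Control by Gowers norms.}
For bounded functions $f_S$ on $G_t$ we claim that
\begin{align}\label{transfer}
\sum_{a_1,\dots,a_s}\nu(a_1)\cdots\nu(a_s)\,\bE_x\prod_Sf_S(a_Sx)\ll L^{-2B}+L^{C}\|f_{\{1,\dots,s\}}\|_{U^s},
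\end{align}
with $C=C(s,A)$. Define $\theta_i$ successively by $\theta_iK(\theta_1)\cdots K(\theta_{i-1})=L^{-2B}$. Let $\nu_i$ be the part of the Fourier expansion of $\nu$ where $|\hat\nu|>\theta_i$, so that $\sum_a|\nu_i(a)|\le K(\theta_i)$. Replace $\nu(a_i)$ by $\nu_i(a_i)$ for $i=1,\dots,s$ in turn. When the other $a_{i'}$ are fixed, the $i$-th change is
\[
\sum_a(\nu-\nu_i)(a)\,\bE_x\,g(x)g'(ax)
\]
with $g,g'$ bounded. This is $O(\theta_i)$ by Parseval's identity, so each replacement costs $O(L^{-2B})$.

What remains is a sum of at most $L^C$ terms, each a bounded multiple of
\[
\bE_{x,a_1,\dots,a_s}\prod_i\xi_i(a_i)\prod_Sf_S(a_Sx).
\]
Write $\xi_i(a_i)=\xi_i(a_ix)\bar\xi_i(x)$ and absorb these factors into $f_{\{i\}}$ and $f_\emptyset$. Then \eqref{gcs} proves \eqref{transfer}.

By the Cauchy--Schwarz inequality, $\Theta(\gam)^2$ is at most the average over $h\in G_t$ of the left side of \eqref{transfer}, with $f_\emptyset$ bounded and $f_S=\partial_h\vp_\gam$ for $S\ne\emptyset$. Since $\bE_h\|\partial_h\vp_\gam\|_{U^s}\le\|\vp_\gam\|_{U^{s+1}}^2$, we get
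\[
\Theta(\gam)\ll L^{-B}+L^{C/2}\|\vp_\gam\|_{U^{s+1}} .
\]
By \eqref{trivial} and Lemma \ref{gowers}, the expression \eqref{prop} is $O(L^{-A})$.
\end{proof}

\section{Proof of Theorem \ref{comp}}

\subsection{Representations correlating with a set of traces}

\begin{prop}\label{sieve}
There is an absolute constant $C_1$ with the following property. Let $\cT\subset[X,2X]$ be a set of $H\le X^{1/10}$ integers. Let $0<\eta_0\le1/8$ and $D\ge(\log X)^{C_1}$, and suppose that $H^{\eta_0}\ge D^{C_1}$. Let $\Pi$ be a finite family of representations of $\Lam$, of dimension at most $D$, such that $\eta(\pi\otimes\bar\pi')\ge\eta_0$ for any two distinct members, and
\begin{align}\label{corr}
\Big|\sum_{t\in\cT}\sum_{\gam\in\cC_t}w(\gam)\chi_\pi(\gam)\Big|\ge\frac HD\qquad(\pi\in\Pi).
\end{align}
Then $\#\Pi\le X^5$.
\end{prop}

\begin{proof}
Apply Lemma \ref{factor} with $K=D^3$. Discard the exceptional classes, and fix one representative $vgv'$, together with its factorization, in each other class. The factors $v,v'$ lie in a set $V$ with $\#V\le D^7X/H\le X$, and $\|g\|\le W:=D^4H$.

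Call two distinct classes \emph{partners} if they have the same $(v,g)$ or the same $(g,v')$. Their representatives then satisfy $|\tr(\gam_1^{-1}\gam_2)|\le Y:=D^7X/H$. The pair of classes is determined by the conjugacy class of the pair $(\gam_1,\gam_2)$. So Lemma \ref{pairs} bounds the number of noncommuting pairs of partners by $H^2Y(\log X)^{O(1)}$. Also, each $\gam_1$ commutes with only $O(\log X)$ elements of trace in $[X,2X]$. Hence there are at most $D^8HX$ ordered pairs of partners. Discard the classes with more than $D^{11}$ partners.

In all we have discarded $O(HX(\log X)^4D^{-3})$ classes. By \eqref{trivial}, they contribute less than $H/2D$ to \eqref{corr}.

For each $g$, let $A_g$ be the $V\times V$ matrix whose $(v,v')$ entry is $Xw(vgv')$ if $(v,g,v')$ is the chosen factorization of a remaining class, and $0$ otherwise. Its row and column sums are at most $D^{12}$, and so is its operator norm. Put
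\[
T_\pi:=\sum_gA_g\otimes\pi(g),
\]
and write $T_\pi(v,v')$ for its blocks. Then
\[
\frac{HX}{2D}\le\Big|\sum_{v,v'}\tr\big(\pi(v)T_\pi(v,v')\pi(v')\big)\Big|\le\#V\cdot D\,\|T_\pi\|_{\rm op},
\]
so $\|T_\pi\|_{\rm op}\ge H^2D^{-10}$. For an integer $m\ge1$ it follows that
\begin{align*}
\#\Pi\,(H^2D^{-10})^{2m}&\le\sum_{\pi\in\Pi}\tr\,(T_\pi T_\pi^*)^m\\
&\le XD^{24m}\sum_{\|g_1\|,\dots,\|g_{2m}\|\le W}\Big|\sum_{\pi\in\Pi}\chi_\pi(g_1g_2^{-1}\cdots g_{2m-1}g_{2m}^{-1})\Big| .
\end{align*}
The counting measure on $\|g\|\le W$ is at most $D^9H^2\mu_W$. Replace it by this measure and apply the Cauchy--Schwarz inequality. The mean of $\chi_\pi\bar\chi_{\pi'}$ at the alternating product is $\tr\,(UU^*)^m$, where $U:=(\pi\otimes\bar\pi')(\mu_W)$. This is at most $D^2$ for $\pi=\pi'$. For distinct members it is at most $D^2(DH^{-\eta_0})^{2m}$, by Lemma \ref{ball}(i). Therefore
\[
\#\Pi\le XD^{64m}\big((\#\Pi)^{1/2}+\#\Pi\,H^{-\eta_0m}\big).
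\]
Choose $m$ with $X^3\le H^{\eta_0m}\le X^4$. If $C_1\ge256$, then $D^{64m}\le X$, and we obtain $\#\Pi\le4X^4$.
\end{proof}

\subsection{Comparison with the congruence closure}

Call $t$ \emph{$P$-regular} if at least a third of the primes in $(P,2P]$ are split for $t$.

\begin{prop}\label{key}
Let $0<b<1$ and $\alpha,\ve>0$. Put $P:=\exp((\log X)^\alpha)$ and $\delta:=\exp(-(\log X)^b)$. The number of $P$-regular $t\in[X,2X]$ with $|I_\Gam(t)-I_{\bGam}(t)|>\delta$ is at most
\[
\exp\big((\log X)^{(1+b)/2+2\alpha+\ve}\big).
\]
\end{prop}

\begin{proof}
We may assume that $(1+b)/2+2\alpha+\ve<1$. Fix an integer $s>2/\ve$. Let $J$ be the least positive even integer with $J^s\ge(\log X)^{(1-b)/2}$, and put
\[
j:=J^s,\qquad l:=\lceil J^2j(\log X)^b\rceil,\qquad D:=P^{2(s+1)l},\qquad\eta_0:=\frac{c_0}{\log P},\qquad H:=\lceil D^{C_1/\eta_0}\rceil .
\]
Here $c_0=c_0(\Gam,s)>0$ is a small constant, fixed in step (iii). Then
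\begin{align}\label{param}
jl\ge J^2\log X,\qquad\log H\ll l(\log P)^2\ll(\log X)^{(1+b)/2+2\alpha+\ve/2}.
\end{align}
Suppose that the proposition fails. We construct a family $\Pi$ contradicting Proposition \ref{sieve}.

\smallskip
\noindent{\bf (i) Choice of the primes.}
Choose $(s+1)l$ primes in $(P,2P]$ independently and uniformly. Call the choice \emph{good} if they are distinct and any $s+1$ of them satisfy the inequality of Proposition \ref{large}, with $s+1$ in place of $s$. For a $P$-regular $t$, all of them split with probability at least $3^{-(s+1)l}$. Conditionally on this, they are independent and uniform in a set of relative density at least $1/3$. The choice then fails to be good with probability $O(l^{s+1}(\log P)^{-A})$, which is less than $1/2$ if $A$ is large.

So, for some good choice, all the primes split for a proportion at least $\frac123^{-(s+1)l}$ of the $t$ counted in the proposition. By \eqref{param}, we can select from these a set $\cT$ of $H$ integers on which \eqref{diff} has constant sign. Divide the primes into $s+1$ sets of size $l$, with products $n_0,\dots,n_s$, and put $n:=n_0\cdots n_s$.

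\smallskip
\noindent{\bf (ii) Many tensor products correlate with $\cT$.}
Choose $\gam\in\bigcup_{t\in\cT}\cC_t$ at random with probability $w(\gam)/\Sigma$, where $\Sigma$ is the total weight. Then choose uniformly one of the $2^{\omega(n)}$ ideals $\fn$ of norm $n$. By \eqref{trivial} and \eqref{diff}, we have $H\delta/R\le\Sigma\ll H(\log X)^2$ and $|\bE\,\vp(\gam)|\ge\delta^2$. Since ideals permute $\cC_t$ and preserve $w$,
\begin{align}\label{inv}
\bE_{\gam,\fn}\,\vp(\fn_d\gam)=\bE\,\vp(\gam)\qquad\text{for every }d\mid n.
\end{align}

For $1\le i\le s$ and $1\le a\le J$, choose independent random divisors $m_{i,a}$ of $n_i$, including each prime independently with probability $1/J$. We call them \emph{labels}. For each of the $j$ indices ${\bf a}\in\{1,\dots,J\}^s$, put $m_{\bf a}:=\prod_im_{i,a_i}$, and choose an independent uniform divisor $e_{\bf a}$ of $n_0$. Put
\[
Z({\bf m},{\bf e}):=\bE_{\gam,\fn}\prod_{\bf a}\vp(\fn_{m_{\bf a}e_{\bf a}}\gam).
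\]
Since $J$ is even, Jensen's inequality, applied in each of the $s$ variables in turn, gives
\[
\bE_{\bf m}\prod_{\bf a}f(m_{1,a_1},\dots,m_{s,a_s})\ge\big(\bE_{\bf m}f(m_{1,1},\dots,m_{s,1})\big)^j
\]
for every real function $f$. Use this with $f(d_1,\dots,d_s)=\bE_{e\mid n_0}\vp(\fn_{d_1\cdots d_se}\gam)$. Averaging over $\gam,\fn$ and using Jensen's inequality once more, we obtain from \eqref{inv} that $\bE_{{\bf m},{\bf e}}Z\ge\delta^{2j}$.

Call a prime \emph{private} to a label if it divides that label and no other. The number of private primes of a label is binomial, with mean at least $l/3J\ge2j$. By Chernoff's bound, some label has fewer than $j$ private primes with probability at most $sJe^{-l/24J}$. Since $|Z|\le R^j$ and $l/J\ge Jj\log(1/\delta)$, this event contributes at most $\delta^{2j}/2$ to the mean of $Z$. We can therefore fix the labels so that each has at least $j$ private primes and $\bE_{\bf e}Z\ge\delta^{2j}/2$.

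Now $Z\ge\delta^{2j}/4$ for a proportion at least $\delta^{2j}/4R^j\ge2^{-jl/2}$ of the $2^{jl}$ tuples ${\bf e}$. Let $\Pi$ be the family, indexed by these tuples, of the representations
\[
\pi_{\bf e}:=\Ind_{\Gam_0(n)}^\Lam\sigma_{\bf e},\qquad\sigma_{\bf e}:=\bigotimes_{\bf a}\rho_{m_{\bf a}e_{\bf a}} .
\]
Their dimension is at most $(3P)^{(s+1)l}R^j\le D$. By \eqref{char}, the sum in \eqref{corr} equals $2^{\omega(n)}\Sigma Z\ge H\delta^{2j+1}/4R\ge H/D$. By \eqref{param}, $\#\Pi\ge2^{jl/2}>X^5$.

\smallskip
\noindent{\bf (iii) The tensor products are separated.}
It remains to show that $\eta(\pi_{\bf e}\otimes\pi_{{\bf e}'})\gg1/\log P$ for ${\bf e}\ne{\bf e}'$. On a small congruence group, this representation is a sum of conjugates of the representations $\sigma_{\bf e}\otimes\sigma_{{\bf e}'}^g$ with $g\in\Lam$. Fix $g$. Then $\sigma_{\bf e}\otimes\sigma_{{\bf e}'}^g=\rho_\cV$, where $\cV$ consists of the $2j$ lattice classes
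\[
v_{\bf a}:=m_{\bf a}e_{\bf a},\qquad v'_{\bf a}:=g\cdot(m_{\bf a}e'_{\bf a}).
\]
All their coordinates are standard or adjacent to the standard vertex. Fix ${\bf a}^*$ with $e_{{\bf a}^*}\ne e'_{{\bf a}^*}$. Say that $g$ \emph{moves} a prime $p\mid n$ if $g\notin\Gam_0(p)$.

We use Lemma \ref{deriv} together with the following variant. Suppose that, for each $p\mid n'$, the members of $\cV_1$ have a common $p$-coordinate $y_p$ adjacent to the standard vertex, while each member of $\cV_0$ has as $p$-coordinate either the standard vertex or one fixed neighbour $x_p\ne y_p$ of it. Then the conclusion of the lemma holds, with $n'$ in place of $n$. The proof is unchanged, because the group $\Delta$ used there fixes both $x_p$ and the standard vertex.

Suppose first that, for each $i$, the element $g$ moves at most half of the private primes of $m_{i,a_i^*}$. For $i=1,\dots,s$ in turn, let $\cV_1$ consist of the current members whose index has $a_i=a_i^*$, and let $\cV_0$ consist of the rest. Apply Lemma \ref{deriv} at the unmoved private primes of $m_{i,a_i^*}$, and continue with $\cV_1\cup\cV_1'$, each copy keeping the index of its original. The family never has more than $2j$ members, and the product of the primes used is at least $P^{j/2}\ge4R^{2j}$, so the lemma applies. After $s$ steps the family consists of the modifications of $v_{{\bf a}^*}$ and $v'_{{\bf a}^*}$. These form two boxes of dimension $s$, each with its $i$-th side supported on the primes of $n_i$.

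Choose a prime $p_0$ dividing exactly one of $e_{{\bf a}^*},e'_{{\bf a}^*}$. Each box has a common $p_0$-coordinate, which is standard for one box and not for the other. One more application of Lemma \ref{deriv}, at $p_0$, leaves a single box of dimension $s+1$. Its sides are supported on the primes of $n_0,\dots,n_s$ respectively.

Suppose next that, for some $i_0$, the element $g$ moves more than half of the private primes of $m_{i_0,a_{i_0}^*}$. Interchanging ${\bf e}$ and ${\bf e}'$ and replacing $g$ by $g^{-1}$ if necessary, we may assume that $e_{{\bf a}^*}>1$. Apply the variant at these moved primes, with $\cV_1=\{v_{\bf a}:a_{i_0}=a_{i_0}^*\}$ and $\cV_0$ the rest of $\cV$. This removes every $v'_{\bf a}$. For each $i\ne i_0$, apply Lemma \ref{deriv} as before, at all the private primes of $m_{i,a_i^*}$. We are left with one box of dimension $s$, with sides supported on the primes of $n_1,\dots,n_s$. Call its representation $\sigma$.

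To return to dimension $s+1$, let $\sigma'$ come from the same box with its coordinate changed at one prime $p_0\mid n_0$. We claim that $\eta(\sigma\otimes\sigma')\ll\eta(\sigma)$. The representation $\sigma'$ is conjugate to $\sigma$, so $\eta(\sigma')=\eta(\sigma)$, and we may assume that this number is small. Given a small $\lambda>\eta(\sigma)$, take equivariant functions $f,f'$ for $\sigma,\sigma'$ on a common congruence quotient of area normalized to $1$, with norm $1$ and with $\int|\nabla f|^2,\int|\nabla f'|^2<\lambda$. By \eqref{selberg}, $|f|$ and $|f'|$ are within $O(\lambda^{1/2})$ of $1$ in $L^2$. Replace $f$ by $f/\max(1,|f|)$, and likewise $f'$; this does not increase the gradients. Then $f\otimes f'$ has norm $\gg1$ and $\int|\nabla(f\otimes f')|^2\le4\lambda$. This proves the claim.

In both cases, $\eta(\rho_\cV)$ is at least a constant times the value of $\eta$ for a box of dimension $s+1$ with sides supported on $n_0,\dots,n_s$. By the first inequality of Proposition \ref{box} and the choice of the primes in (i), this is $\gg1/\log P$. So, if $c_0$ is small enough, $\Pi$ satisfies all the hypotheses of Proposition \ref{sieve}. This contradicts $\#\Pi>X^5$.
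\end{proof}

\subsection{Split primes}

\begin{lem}\label{zeros}
Let $1/\log X\le\theta\le1/4$. For all but $X^{O(\theta)}(\log X)^{O(1)}$ integers $3\le t\le X$, we have, for every $2\le y\le X$,
\[
\frac1y\Big|\sum_{p\le y}\psi_t(p)\log p\Big|+\Big|\sum_{p>y}\frac{\psi_t(p)}p\Big|\le y^{-\theta}(\log X)^{O(1)} .
\]
There are no exceptions if no $L(s,\psi_t)$ vanishes in $\mathrm{Re}\,s>1-\theta$.
\end{lem}

\begin{proof}
The conductor of $\psi_t$ is at most $X^2$. Each character arises from $O(\log X)$ values of $t$, since $\epsilon_t\le X$ is a unit in its field. By \cite[Theorem 12.2]{Mo}, the primitive Dirichlet $L$-functions of conductor at most $Q$ have in total $O((Q^2T)^{3\theta}(\log QT)^{14})$ zeros with real part at least $1-\theta$ and height at most $T$. Take $Q=X^2$ and $T=X^{10}$, and discard the $t$ for which $L(s,\psi_t)$ has a zero of height at most $T$ and real part greater than $1-\theta$. For the other $t$, the explicit formula \cite[Chapter 19]{Da} gives
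\[
\sum_{p\le u}\psi_t(p)\log p\ll(u^{1-\theta}+uX^{-10})(\log uX)^2\qquad(u\ge2).
\]
Use this for $u\le e^X$ and the Siegel--Walfisz theorem for $u>e^X$. The lemma follows by partial summation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
By \eqref{mI}, it suffices to count the $t\in[X,2X]$ with $|I_\Gam(t)-I_{\bGam}(t)|>\exp(-(\log X)^b)$, and to sum over dyadic intervals. Put $\alpha:=(1-b)/6$ and $P:=\exp((\log X)^\alpha)$. Apply Lemma \ref{zeros} up to $2X$, with $\theta=(\log\log X)^2/\log P$. Only $O(\log X)$ primes divide $t^2-4$, so all but $\exp((\log X)^{1-\alpha+\ve})$ of the integers $t\in[X,2X]$ are $P$-regular. Since
\[
1-\alpha=\frac{1+b}2+2\alpha=\frac{5+b}6,
\]
Proposition \ref{key} gives the first assertion. If there is a fixed zero-free half-plane, every $t$ is $P$-regular for any fixed $0<\alpha<1$, and we take $\alpha$ small.
\end{proof}

\section{Proof of Theorem \ref{main}}

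\subsection{Description of $c_\Gam^{(k)}({\bf r})$}

Let $t\in\bZ_p$ and $e\ge0$, and put $D:=(t^2-4)/p^{2e}$. If $D$ is a $p$-adic discriminant, that is, $D\in\bZ_p$ and $D\equiv0,1\bmod4\bZ_p$, put
\[
\beta_{p,e}(t):=p^{-e}\Big(1-\Big(\frac Dp\Big)\frac1p\Big)^{-1}.
\]
Otherwise put $\beta_{p,e}(t):=0$. Let $\beta_p:=\sum_{e\ge0}\beta_{p,e}$.

Fix $n\ge2$ with $\Gam(n)\subset\bGam$. Let $\beta_0$ be the density of the trace of a Haar random element of the closure of $\Gam$ in $\prod_{p\mid n}\SL(\bZ_p)$; the proof below shows that it exists and is continuous. All integrals in this section are over local rings with their Haar probability measures. Put
\[
B_0(t):=\prod_{i=1}^k\beta_0(t+r_i),\qquad B_p(t):=\prod_{i=1}^k\beta_p(t+r_i).
\]

\begin{prop}\label{local}
{\rm(i)} We have $\beta_0\ll1$ and $\beta_p=1+O(1/p)$. For $a\ge5$, the function $\beta_0$ varies by $O(2^{-a/2})$ on each class modulo $n^a$, and $\beta_p$ varies by $O(2^{-a/2}/p)$ on each class modulo $p^a$.

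\noindent{\rm(ii)} If the conductor of $\psi_t$ does not divide $n$, then $I_{\bGam}(t)=\beta_0(t)\prod_{p\nmid n}\beta_p(t)$, with the primes taken in increasing order.

\noindent{\rm(iii)} We have $\int B_p=1+O(p^{-2})$ uniformly in ${\bf r}$, and
\[
c_\Gam^{(k)}({\bf r})=\int B_0\cdot\prod_{p\nmid n}\int B_p .
\]
\end{prop}

\begin{proof}
Say that $g\in\SL(\bZ_p)$ has \emph{depth} $e$ if $g=a+p^eM$, with $a\in\bZ_p$ and $M$ integral and nonscalar modulo $p$. If $\tr g=t$, then
\begin{align}\label{M}
\tr M=\frac{t-2a}{p^e},\qquad\det M=\frac{a^2-at+1}{p^{2e}} .
\end{align}
An $a$ making these integral exists exactly when $D$ is a discriminant, and it is then unique modulo $p^e$. As $M$ is conjugate to a companion matrix, the $\GL(\bZ_p)$-class of $g$ is determined by $t$ and $e$.

The map $(\tr,\det)$ is a submersion modulo $p$ at nonscalar matrices. Exactly $(p^2-1)(1-(\frac Dp)p^{-1})^{-1}$ nonscalar matrices over $\bF_p$ have the characteristic polynomial \eqref{M}. The substitution $g=a+p^eM$ scales volumes of matrices by $p^{-4e}$, and volumes of pairs $(\tr,\det)$ by $p^{-3e}$. Dividing by the density $1-p^{-2}$ of the determinant at $1$, we find that $\beta_{p,e}$ is the density of the trace on the elements of depth $e$ in $\SL(\bZ_p)$. In particular $\int\beta_p=1$.

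Let $\chi^*$ be the average of $\chi_{\bGam}$ under conjugation by $\GL(\bZ/n\bZ)$. It is a function $\chi^*(t,{\bf e})$ of the trace and of the depths ${\bf e}=(e_p)_{p\mid n}$. The trace has the same distribution under $\chi^*\,dg$, under $\chi_{\bGam}\,dg$, and under the Haar measure of the closure of $\Gam$. Hence
\begin{align}\label{beta0}
\beta_0(t)=\sum_{\bf e}\chi^*(t,{\bf e})\prod_{p\mid n}\beta_{p,e_p}(t).
\end{align}
The function $\beta_{p,e}$ is $O(p^{-e})$ and has period $p^{2e+3}$. By \eqref{M}, the term of index ${\bf e}$ in \eqref{beta0} has period $n\prod_{p\mid n}p^{2e_p+3}$. This proves (i).

In (ii), every class in $(\bZ/n\bZ)^\times$ contains split primes. For such a prime $p=N\fp$ we have $\chi_{\bGam}(\fp\gam)=\chi_{\bGam}(g^{-1}\gam g)$, where $g$ is any matrix modulo $n$ of determinant $p$. Averaging over the classes gives $I_{\bGam}(t)=\sum_{\gam\in\cC_t}w(\gam)\chi^*(\gam)$. Now group the $\gam$ by $u_\gam=\prod p^{e_p}$ and use the class number formula of \S2.1. Together with \eqref{beta0}, this gives (ii).

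The estimate in (iii) follows from $\beta_p=1+O(1/p)$ and $\int\beta_p=1$. The groups $\Gam$ and $\bGam$ have the same image modulo every $N$. So, for $n\mid N$, the number $NF_\Gam(m;N)$ is the mean of $\beta_0\prod_{p\mid N,\,p\nmid n}\beta_p$ on the class $m\bmod N$. The expression in \eqref{const} is thus a product of local factors. They tend to $\int B_0$ and $\int B_p$ by (i), and the factor at $p\nmid n$ is $1+O(p^{-2})$ uniformly in $N$. This proves (iii).
\end{proof}

\subsection{Approximation of $I_\Gam(t)$ by periodic functions}

Let $x,h,\ve$ be as in Theorem \ref{main}. Put $y:=\exp(\sqrt{\log x})$, $a:=\lceil(\log x)^{\ve/3}\rceil$ and
\[
\beta^{(y)}(t):=\beta_0(t)\prod_{p\le y,\ p\nmid n}\beta_p(t).
\]
For $t\ll x$, both $I_\Gam(t)$ and $\beta^{(y)}(t)$ are at most $(\log x)^{O(1)}$.

\begin{lem}\label{approx}
For every interval $\mathcal I\subset[x/2,3x]$ of length $h$,
\[
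\sum_{t\in\mathcal I}|I_\Gam(t)-\beta^{(y)}(t)|\ll h\exp\big(-\tfrac12(\log x)^{\ve/4}\big).
\]
\end{lem}

\begin{proof}
Cover $[x/2,3x]$ by three intervals $[X,2X]$. In each, apply Proposition \ref{key} with all three parameters equal to $\ve/4$. It shows that $|I_\Gam(t)-I_{\bGam}(t)|\ll\exp(-(\log x)^{\ve/4})$ for all but $O(h^{1/2})$ of the $P$-regular $t$.

Since $\sum_{t\bmod p}(\frac{t^2-4}p)=-1$ for odd $p$, expanding the square gives
\[
\sum_{t\in\mathcal I}\Big|\sum_{P<p\le2P}\Big(\frac{t^2-4}p\Big)\Big|^2\ll hP+P^4 .
\]
So only $O(h(\log P)^2/P)$ integers in $\mathcal I$ fail to be $P$-regular. We may therefore replace $I_\Gam$ by $I_{\bGam}$.

Proposition \ref{local}(ii) applies to all but $O(\log x)$ values of $t$, and gives
\[
I_{\bGam}(t)=\beta^{(y)}(t)\exp\Big(\sum_{p>y}\frac{\psi_t(p)}p+O\Big(\frac{\log x}y\Big)\Big).
\]
Apply Lemma \ref{zeros} with $X=3x$ and $\theta=a/\log y$. The exponential is then $1+O(e^{-a/2})$, with at most $\exp(O(a\sqrt{\log x}))\le h^{1/2}$ exceptions.
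\end{proof}

\subsection{Completion of the proof}

By \eqref{mI} and Lemma \ref{approx}, we may replace each $m_\Gam(t)$ by $\beta^{(y)}(t)\,t/\log t$. We have
\[
\prod_{i=1}^k\beta^{(y)}(t+r_i)=\sum_db_d(t),\qquad b_d:=B_0\prod_{p\mid d}(B_p-1),
\]
where $d$ runs over the squarefree products of primes $p\le y$ with $p\nmid n$. By Proposition \ref{local}(i), $|b_d|\ll C^{\omega(d)}/d$ for some $C=C(k)$. By Rankin's trick,
\[
\sum_{d>y^a}\frac{C^{\omega(d)}}d\le e^{-a}\prod_{p\le y}\Big(1+\frac{eC}p\Big)\le e^{-a}(\log x)^{O(1)} .
\]
For $d\le y^a$, the function $b_d$ varies by $O(2^{-a/2}C^{\omega(d)}/d)$ on each class modulo $(nd)^a$, after enlarging $C$. This modulus is at most $\exp(O(a^2\sqrt{\log x}))\le h^{1/2}$. So, for $0\le h'\le h$,
\[
\sum_{x<t\le x+h'}b_d(t)=h'\int b_d+O\Big(\big(2^{-a/2}h+h^{1/2}\big)\frac{C^{\omega(d)}}d\Big).
\]
By Proposition \ref{local}(iii), $\sum_d\int b_d=c_\Gam^{(k)}({\bf r})+O(1/y)$. Summing over $d$, we obtain
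\[
\sum_{x<t\le x+h'}\prod_{i=1}^k\beta^{(y)}(t+r_i)=h'\,c_\Gam^{(k)}({\bf r})+O(he^{-a/4}),
\]
uniformly in $h'$ and ${\bf r}$. Partial summation against $\prod_i(t+r_i)/\log(t+r_i)$ proves Theorem \ref{main}. \qed

\section{Examples}

In this section we give $c_\Gam^{(2)}({\bf 0})$ for two families of noncongruence subgroups. We use the local factors found in \cite{BLS,Pe,Ha}:
\[
\int\beta_2^2=\frac{1015}{864},\qquad\int\beta_p^2=\frac{p^2(p^3+p^2-p-3)}{(p-1)^2(p+1)^3}\quad(p\ge3).
\]

\subsection{The case of prime index}

A noncongruence subgroup $\Gam$ of prime index has $\bGam=\Lam$. All its correlations therefore coincide with those of the modular group. In particular,
\[
c_\Gam^{(2)}({\bf 0})=\frac{1015}{864}\prod_{p\ge3}\frac{p^2(p^3+p^2-p-3)}{(p-1)^2(p+1)^3}.
\]

\subsection{The case of the Fermat groups}

The group $\Gam(2)/\{\pm I\}$ is free of rank two. Let $\Phi(N)$ be the kernel of the resulting map $\Gam(2)\to(\bZ/N\bZ)^2$, and suppose that $N>1$ is prime to $6$. Since $\SL(\bZ_p)$ is perfect for $p\ge5$, the order of an abelian congruence quotient of $\Gam(2)$ has no prime factor greater than $3$. So the congruence closure of $\Phi(N)$ is $\Gam(2)$.

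By \eqref{beta0}, $\beta_0=6(\beta_2-1)$ on even $t$, and $\beta_0=0$ on odd $t$. Since $\beta_2=2/3$ on odd $t$, we get $\int\beta_0^2=36\big(\frac{1015}{864}-1-\frac1{18}\big)=\frac{103}{24}$. Hence
\[
c_{\Phi(N)}^{(2)}({\bf 0})=\frac{103}{24}\prod_{p\ge3}\frac{p^2(p^3+p^2-p-3)}{(p-1)^2(p+1)^3}.
\]

\end{document}
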